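\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Rational chain connectedness in mixed characteristic]{A short proof of rational chain connectedness for globally $+$-regular varieties in mixed characteristic}
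\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\"Ozavc\i, Patakfalvi, Tucker, Waldron and Xu used the minimal model program to prove rational chain connectedness of three-dimensional globally $+$-regular pairs in mixed characteristic $(0,p)$, when $p>5$ and $K_X+\Delta$ is $\bQ$-Cartier. We deduce this in about a page, without either restriction, from Bhatt's theorem on killing cohomology by finite covers and Enriques' criterion for ruledness. The same method, applied to curves, gives the result in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

Over a field of characteristic zero, varieties of Fano type are rationally connected \cite{Cam92,KMM92,Zha06,HM07}. In mixed characteristic, the globally $+$-regular varieties of \cite{BMP} are conjectured to be of Fano type, so they too should be connected by rational curves. The main theorem of \"Ozavc\i, Patakfalvi, Tucker, Waldron and Xu \cite[Theorem 4.7]{OPTWX} confirms this for three-dimensional pairs $(X,\Delta)$ over a DVR of residue characteristic $p>5$ with $K_X+\Delta$ $\bQ$-Cartier. Their proof rests on the minimal model program, the base point free theorem and the abundance theorem for arithmetic threefolds, together with \cite{HM07}. In this paper we give a proof which uses none of these, and which needs neither of the two hypotheses.

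\begin{theorem*}[Theorem \ref{thm:threefold}]
Let $R$ be a DVR of mixed characteristic, and let $(X,\Delta)$ be a globally $+$-regular pair, projective over $R$, with $H^0(X,\sO_X)=R$ and $\dim X\leq 3$. Then every geometric fiber of $X\to\Spec(R)$ is rationally chain connected.
\end{theorem*}

The argument runs as follows. Suppose that the generic fiber, of dimension $d$, carries a pluricanonical form. After extracting a root of this form, a non-torsion class in $H^d(X,\omega_X)$ comes from the cohomology of the structure sheaf. By Bhatt's theorem it becomes divisible by any given power of $p$ on a further cover. Since all covers split, it is infinitely $p$-divisible on $X$, which is absurd. So there are no pluricanonical forms, and Enriques' criterion supplies the rational curves.

The second mixed characteristic result of \cite{OPTWX}, Theorem 4.4, allows any dimension. It asks that the base have a dense set of closed points, that $K_X+\Delta$ be $\bQ$-Cartier, and that either the pair be \emph{strongly} globally $+$-regular or the non-vanishing conjecture hold. We recover it without these assumptions, and without the minimal model program in any characteristic.

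\begin{theorem*}[Corollary \ref{cor:base}]
Let $(X,\Delta)$ be a globally $+$-regular pair, and let $f\colon X\to Z$ be a flat projective morphism to an integral excellent scheme of mixed characteristic, with $f_*\sO_X=\sO_Z$. Then the generic fiber of $f$ is rationally connected, and every geometric fiber is rationally chain connected.
\end{theorem*}

The idea of combining a cyclic cover with the killing of top cohomology is taken from \cite[Lemma 4.2]{OPTWX}. There it is carried out on a closed fiber having no component in the given divisor, which is why many closed points are needed. Our observation is that one fiber suffices if all powers of $p$ are used. The appeal to the classification of surfaces follows the positive characteristic arguments of \cite[Proposition 3.5]{GLP} and \cite[Theorem 9.1, Proposition 11.1]{KV}. In higher dimension we argue on the base of the maximal rationally connected fibration, as in \cite{Zha06,HM07}. The new step there is to transfer the splittings from $X$ to curves covering that base.

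Two recent preprints are related to ours, although we use neither. Jovinelly, Lehmann and Riedl \cite{JLR} prove that globally $F$-regular varieties in characteristic $p$ are rationally chain connected, by means of foliations and inseparable covers. A proof of the non-vanishing conjecture is announced in \cite{OAI}. It would make \cite[Theorem 4.4(2)]{OPTWX} unconditional, but that statement does not apply over a DVR. Our paper concerns mixed characteristic only, and does not address the equal characteristic analogue \cite[Corollary 5.3]{OPTWX}.

\section{Preliminaries}

\subsection{Conventions}

Schemes are assumed excellent. Throughout, $R$ is a DVR whose fraction field $k$ has characteristic zero and whose residue field has characteristic $p>0$. A subscript $\eta$ denotes restriction to the generic fiber, and $K(Y)$ is the function field of $Y$. A \emph{finite cover} of an integral scheme is a finite surjective morphism from a normal integral scheme. An \emph{alteration} is a proper, surjective, generically finite morphism of integral schemes. We call it \emph{Galois} if the extension of function fields is Galois. A Weil divisor is \emph{$\bQ$-effective} if some positive multiple of it is linearly equivalent to an effective divisor. Results quoted from complex geometry are used in characteristic zero by the Lefschetz principle.

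\subsection{Globally \texorpdfstring{$+$}{+}-regular varieties}

\begin{definition}[{\cite[Definition 6.1]{BMP}}]
Let $X$ be a normal integral scheme whose closed points have positive residue characteristic, and let $\Delta\geq0$ be a $\bQ$-divisor. One calls $(X,\Delta)$ \emph{globally $+$-regular} if $\sO_X\to\pi_*\sO_{X'}(\lfloor\pi^*\Delta\rfloor)$ has an $\sO_X$-linear retraction for each finite cover $\pi\colon X'\to X$.
\end{definition}

Restricting the retraction to $\pi_*\sO_{X'}$ shows that $X=(X,0)$ is then globally $+$-regular, so the boundary will play no role. Strongly globally $+$-regular pairs in the sense of \cite{OPTWX} are in particular globally $+$-regular.

It is convenient to allow poles, as one does for globally sub-$F$-split pairs (see for instance \cite{BBC}). For threefolds only the case $E=0$ is needed.

\begin{definition}
Let $E\geq 0$ be a Weil divisor on a normal integral scheme $Y$. We say that $Y$ \emph{splits with poles along $E$} if for each finite cover $\pi\colon Y'\to Y$ there is an $\sO_Y$-linear map $\phi\colon\pi_*\sO_{Y'}\to\sO_Y(E)$ with $\phi(1)=1$.
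\end{definition}

This property passes to localizations of $Y$, since a finite cover of a localization extends to $Y$ by normalization. Our one input from mixed characteristic is the following theorem of Bhatt.

\begin{theorem}[{\cite[Theorems 1.10 and 3.1]{Bha20}}]\label{thm:bhatt}
Let $Y$ be an integral scheme, proper and surjective over an excellent domain of characteristic zero. There is a finite cover $Y'\to Y$ such that the pullback $H^i(Y,\sO_Y/p)\to H^i(Y',\sO_{Y'}/p)$
\begin{enumerate}
\item[(a)] is zero for $i>0$, and
\item[(b)] has image contained in $H^0(Y',\sO_{Y'})/p$ for $i=0$.
\end{enumerate}
\end{theorem}

Section \ref{sec:three} uses only part (a) over a DVR. This is the case \cite[Proposition 3.1(a)]{BMP} on which \cite{OPTWX} also relies. Applying it $n$ times gives:
\begin{equation}\label{eq:div}
\text{for $i>0$, a class in $H^i(Y,\sO_Y)$ becomes divisible by $p^n$ on some finite cover.}\tag{$*$}
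\end{equation}

\subsection{Rational chain connectedness}

Following \cite[IV.3.2]{Kol96}, a proper scheme $X$ over a field is \emph{rationally chain connected} if it receives a morphism from a proper family $\mathcal C\to T$ of geometrically connected curves with geometrically rational components, with $T$ of finite type, such that $\mathcal C\times_T\mathcal C\to X\times X$ is dominant. It is \emph{rationally connected} if the curves can be taken geometrically irreducible. Both properties can be tested after a field extension. A variety over an uncountable algebraically closed field is rationally chain connected if any two closed points are joined by a chain of rational curves \cite[IV.3.6]{Kol96}.

The next lemma is standard, see \cite[IV.3.5]{Kol96}. We include the proof by stable maps, which is also indicated in \cite[Section 2.4]{OPTWX}.

\begin{lemma}\label{lem:special}
Let $X\to Z$ be flat and projective, with $Z$ integral. If the generic fiber is geometrically integral and rationally chain connected, then every geometric fiber is rationally chain connected.
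\end{lemma}

\begin{proof}
We may assume that $Z$ is affine and that the relative dimension is positive, as otherwise $X=Z$. By flatness $X\times_ZX$ is irreducible. Its geometric generic point is a pair of points joined by a chain of rational curves, hence by a two-pointed stable map of genus zero, say of degree $e$. The stack $\overline{\mathcal M}_{0,2}(X/Z,e)$ is proper over $Z$ by \cite[Theorem 2.8 and \S2.5]{AO}, so its evaluation map to $X\times_ZX$ is surjective. Pull back the universal curve to a scheme of finite type covering the stack. This gives the required family in every fiber.
\end{proof}

The following is needed only in Section \ref{sec:all}.

\begin{theorem}\label{thm:mrc}
Let $X$ be a geometrically integral projective variety over a field of characteristic zero. If $X$ is not rationally connected, there is a dominant rational map $X\dashrightarrow B$ with geometrically integral generic fiber such that $\dim B>0$ and every smooth projective model of $B$ has pseudo-effective canonical divisor.
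\end{theorem}

This map is the maximal rationally connected fibration of a resolution \cite[IV.5]{Kol96}, which descends to the ground field because it is unique. Its base is not uniruled by \cite[Corollary 1.4]{GHS}, and the last assertion is then \cite[Corollary 0.3]{BDPP}.

\section{Rational chain connectedness of globally \texorpdfstring{$+$}{+}-regular threefolds in mixed characteristic}\label{sec:three}

\begin{setting}\label{setting}
Let $X$ be a globally $+$-regular scheme, projective over $R$, with $H^0(X,\sO_X)=R$. Then $X$ is flat over $R$. Since $k$ has characteristic zero, $X_\eta$ is geometrically normal and geometrically integral.
\end{setting}

In this setting one has the known vanishing \cite[Proposition 6.13]{BMP}
\begin{equation}\label{eq:H1}
H^1(X,\sO_X)=0.\tag{$**$}
\end{equation}
Indeed, by \eqref{eq:div} and the splitting of finite covers every class is divisible by $p$, and Nakayama's lemma applies. Both of our theorems come from the next lemma.

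\begin{lemma}\label{lem:key}
Let $Y$ be a normal integral scheme, flat and projective over $R$, with $d=\dim Y_\eta>0$. If $Y$ splits with poles along $E$, then $K_{Y_\eta}-E_\eta$ is not $\bQ$-effective.
\end{lemma}

\begin{proof}
Extend $K_{Y_\eta}-E_\eta$ to a Weil divisor $D$ on $Y$. Suppose that $rD+\Div(u)$ is effective on $Y_\eta$ for some $r>0$ and $u\in K(Y)^\times$. After multiplying $u$ by a power of $p$, it is effective on all of $Y$. Let $\pi_1\colon Y_1\to Y$ be the finite cover obtained by adjoining an $r$-th root $v$ of $u$. Then $v$ is a nonzero section of $\sO_{Y_1}(\pi_1^*D)$. Consider the maps
\begin{align*}
j&\colon H^d(Y,\sO_Y(D))\longrightarrow M:=H^d(Y,\sO_Y(D+E)),\\
v&\colon H^d(Y_1,\sO_{Y_1})\longrightarrow H^d(Y_1,\sO_{Y_1}(\pi_1^*D)).
\end{align*}
On the generic fiber, each is induced by an injection of sheaves whose cokernel is supported in dimension less than $d$. So both become surjective after inverting $p$. Moreover $M[1/p]=H^d(Y_\eta,\omega_{Y_\eta})$ is nonzero, being dual to $\Hom(\omega_{Y_\eta},\omega_{Y_\eta})$. Take a class whose image under $j$ is not torsion and multiply it by a large power of $p$. We obtain classes $\alpha$ and $\beta$ with
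\[
j(\alpha)\neq0\qquad\text{and}\qquad\pi_1^*\alpha=v\beta .
\]

Fix $n$. By \eqref{eq:div} there is a finite cover $Y_2\to Y_1$ on which $\beta=p^n\beta'$. Let $\pi\colon Y_2\to Y$ be the composite, and choose $\phi\colon\pi_*\sO_{Y_2}\to\sO_Y(E)$ with $\phi(1)=1$. The $K(Y)$-linear extension of $\phi$ sends $\pi_*\sO_{Y_2}(\pi^*D)$ into $\sO_Y(D+E)$, as one checks at the codimension one points of $Y$, where $D$ is principal. Therefore
\[
j(\alpha)=\phi(\pi^*\alpha)=p^n\phi(v\beta')\in p^nM.
\]
But $M$ is a finite $R$-module, so $\bigcap_np^nM=0$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:threefold}
In Setting \ref{setting}, if $\dim X\leq3$, then every geometric fiber of $X\to\Spec(R)$ is rationally chain connected.
\end{theorem}

\begin{proof}
Let $S$ be the base change of $X_\eta$ to an uncountable algebraically closed field. By Lemma \ref{lem:special} it suffices to treat $S$. It is a normal projective variety of dimension at most two, and $H^1(S,\sO_S)=0$ by \eqref{eq:H1}. If $\dim S\leq1$, then $S$ is a point or $\bP^1$.

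Let $S$ be a surface. Lemma \ref{lem:key} with $E=0$ gives $H^0(S,\sO_S(rK_S))=0$ for all $r>0$, so all plurigenera of a resolution of $S$ vanish. By Enriques' criterion \cite[Theorem VI.17]{Bea}, such a surface is birational to $\Gamma\times\bP^1$ for a smooth projective curve $\Gamma$. Blowing up points of $\Gamma\times\bP^1$, we obtain a resolution $\sigma\colon\widetilde S\to S$ and a morphism $\rho\colon\widetilde S\to\Gamma$ whose fibers are trees of rational curves.

Suppose that $\sigma$ contracts a curve dominating $\Gamma$ to a point $x$. That curve meets every fiber of $\rho$, so every point of $S$ is joined to $x$ by a chain of rational curves, and we are done. Otherwise $\rho$ is constant on the fibers of $\sigma$, which are connected, so $\rho$ factors through $S$. The injection $H^1(\Gamma,\sO_\Gamma)\to H^1(\widetilde S,\sO_{\widetilde S})$ then factors through $H^1(S,\sO_S)=0$. Hence $\Gamma\cong\bP^1$ and $S$ is rational.
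\end{proof}

\section{Rational connectedness of globally \texorpdfstring{$+$}{+}-regular varieties in arbitrary dimension}\label{sec:all}

We will apply Lemma \ref{lem:key} to the generic member of a family of curves covering the variety $B$ of Theorem \ref{thm:mrc}. To move the splittings there, we first extend them from finite covers to alterations. The next lemma is the projective form of Bhatt's result that splinters are derived splinters, see \cite{Bha12} and \cite[Remark 1.11]{Bha20}.

\begin{lemma}\label{lem:derived}
In Setting \ref{setting}, for every alteration $\mu\colon W\to X$ the map $\sO_X\to\bR\mu_*\sO_W$ has a retraction in the derived category.
\end{lemma}

\begin{proof}
Let $\sO_{X^+}$ and $\sO_{W^+}$ be the integral closures of $\sO_X$ and $\sO_W$ in an algebraic closure of $K(W)$. They are filtered unions of structure sheaves of finite covers, and $\mu_*\sO_{W^+}=\sO_{X^+}$. Apply Theorem \ref{thm:bhatt} to the finite covers of $W$ over the affine open subsets of $X$. It shows that $\sO_{X^+}/p^n\to\bR\mu_*(\sO_{W^+}/p^n)$ is an isomorphism for $n=1$, and hence for all $n$.

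Form an exact triangle $N\xrightarrow{e}\sO_X\to\bR\mu_*\sO_W$. By the above, the composite $N\to\sO_{X^+}/p^n$ is zero. Since $N$ is bounded with coherent cohomology, $\Hom(N,-)$ commutes with filtered colimits of quasi-coherent sheaves. So $N\to\pi_*\sO_{X'}/p^n$ is zero for some finite cover $\pi\colon X'\to X$. This cover splits, so $N\to\sO_X/p^n$ is zero. Thus $e$ is divisible by every $p^n$ in the finite $R$-module $\Hom(N,\sO_X)$, and $e=0$.
\end{proof}

For an alteration $\mu\colon W\to X$, let $\mu^!$ be the right adjoint of $\bR\mu_*$. The complex $\mu^!\sO_X$ has coherent cohomology and commutes with flat base change, see \cite{Har66} and \cite[Chapter 4]{Lip}. Its generic stalk is $\Hom_{K(X)}(K(W),K(X))$, which we identify with $K(W)$ so that the trace corresponds to $1$. Let
\[
\omega_{W/X}\subset K(W)
\]
be the image of $\mathcal H^0(\mu^!\sO_X)$. This coherent sheaf equals $\sO_W$ above any open subset of $X$ over which $\mu$ is finite \'etale.

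\begin{lemma}\label{lem:galois}
In Setting \ref{setting}, let $\mu\colon W\to X$ be a Galois alteration. For each finite cover $\pi\colon W'\to W$ there is an $\sO_W$-linear map $\pi_*\sO_{W'}\to\omega_{W/X}$ sending $1$ to $1$.
\end{lemma}

\begin{proof}
Let $L$ be a Galois closure of $K(W')/K(X)$, with group $G$. Choose an alteration $\rho\colon W''\to W$ with function field $L$ which factors through $W'$ and on which $G$ acts over $X$. For example, normalize $W'$ in $L$ and take the closure of $\Spec(L)$ in the fiber product over $X$ of the $G$-conjugates of this model.

Lemma \ref{lem:derived} gives a retraction $\phi\colon\bR(\mu\rho)_*\sO_{W''}\to\sO_X$. Choose one lift $\gamma_i\in G$ of each element of $\Gal(K(W)/K(X))$, and put $\Phi=\sum_i\phi\circ\gamma_i$. For $a\in K(W)$ we have $\Phi(a)=\phi(\Tr a)=\Tr a$. So the adjoint map $\bR\rho_*\sO_{W''}\to\mu^!\sO_X$ sends $1$ to $1$ at the generic point. Now take $\mathcal H^0$ and restrict to $\pi_*\sO_{W'}\subset\rho_*\sO_{W''}$.
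\end{proof}

We can now pass from $X$ to a multisection of a rational fibration of $X_\eta$.

\begin{proposition}\label{prop:transfer}
In Setting \ref{setting}, let $U\subset X_\eta$ be open, and let $g\colon U\to B$ be a flat morphism with geometrically integral generic fiber to a smooth projective $k$-variety. Let $Y$ be a normal integral scheme, flat and projective over $R$, with $Y_\eta$ smooth. Suppose that we are given an $R$-morphism $\iota\colon Y\to X$ and a Galois alteration $h\colon Y_\eta\to B$ such that $V:=\iota^{-1}(U)$ is nonempty and $h=g\iota$ on $V$. Then $Y$ splits with poles along a divisor $E$ satisfying
\[
E|_V\sim(K_{Y_\eta}-h^*K_B)|_V.
\]
\end{proposition}

\begin{proof}
The scheme $W^\circ=U\times_BY_\eta$ is flat over $Y_\eta$ with integral generic fiber, so it is integral. Let $W$ be its closure in $X\times_RY$, with projections $\mu\colon W\to X$ and $q\colon W\to Y$. Then $\mu^{-1}(U)=W^\circ$, and $\mu$ is a Galois alteration because $K(W)=K(X)\otimes_{K(B)}K(Y)$. The morphism $s=(\iota,\mathrm{id})$ maps $V$ into $W^\circ$, so it defines a section $s\colon Y\to W$ of $q$.

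Flat base change along $g$ gives
\[
\omega_{W/X}|_{W^\circ}\cong q^*h^!\sO_B\cong q^*\sO_{Y_\eta}(K_{Y_\eta}-h^*K_B).
\]
By Lemma \ref{lem:galois}, $1$ is a global section of $\omega_{W/X}$. It generates this sheaf at the generic point of $s(Y)$, since that point lies over the generic point of $B$, near which $h$ is finite \'etale. Hence the double dual of $s^*\omega_{W/X}$, with its section $1$, is $\sO_Y(E)$ for a Weil divisor $E\geq0$. The displayed formula shows that $E|_V$ has the required class.

Let $\pi\colon Y'\to Y$ be a finite cover. Let $\pi'\colon W'\to W$ be the normalization of a component of $W\times_YY'$ dominating $W$. Lemma \ref{lem:galois} provides maps
\[
q^*\pi_*\sO_{Y'}\longrightarrow\pi'_*\sO_{W'}\longrightarrow\omega_{W/X}
\]
sending $1$ to $1$. Pulling back by $s$ gives $\pi_*\sO_{Y'}\to s^*\omega_{W/X}\to\sO_Y(E)$, which also sends $1$ to $1$.
\end{proof}

The last ingredient replaces the non-vanishing conjecture. It is an elementary variant of Nakayama's description of divisors of numerical dimension zero \cite[Chapter V]{Nak}.

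\begin{lemma}\label{lem:num}
Let $h\colon T\to B$ be an alteration of smooth projective $k$-varieties of dimension $m>0$, and let $H$ be a nef and big divisor on $T$. If $D$ is a pseudo-effective divisor on $B$ with $h^*D\cdot H^{m-1}=0$, then $D$ is numerically equivalent to an effective $\bQ$-divisor.
\end{lemma}

\begin{proof}
Write $H\sim_{\bQ}h^*A+F$ with $A$ an ample $\bQ$-divisor and $F\geq0$. Let $P_1,\dots,P_l$ be the prime divisors contained in $h(\Supp F)$. Any other prime divisor $P$ is the image of a prime divisor $Q\not\subset\Supp F$. As $H$ and $h^*A$ are nef and $F|_Q\geq0$, we get
\[
h^*P\cdot H^{m-1}\geq Q\cdot H^{m-1}\geq Q\cdot(h^*A)^{m-1}\geq P\cdot A^{m-1}.
\]
In $N^1(B)_{\mathbb R}$, write $D$ as a limit of effective $\bQ$-divisors $D_i+N_i$, where $N_i$ is supported on the $P_j$ and $D_i$ contains none of them. Then
\[
0\leq D_i\cdot A^{m-1}\leq h^*(D_i+N_i)\cdot H^{m-1}\longrightarrow0.
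\]
Since $A^{m-1}$ is positive on every nonzero pseudo-effective class, $D_i\to0$. So the class of $D$ lies in the closed cone spanned by $P_1,\dots,P_l$. Being rational, it is a nonnegative rational combination of them.
\end{proof}

\begin{theorem}\label{thm:all}
In Setting \ref{setting}, the generic fiber $X_\eta$ is rationally connected.
\end{theorem}

\begin{proof}
Suppose not. Let $g\colon X_\eta\dashrightarrow B$ be as in Theorem \ref{thm:mrc}, and set $m=\dim B>0$. By flattening \cite[I.5.2.2]{RG} and resolution of singularities, we may assume that $B$ is smooth and projective and that the closure of the graph of $g$ is flat over $B$. Since $X_\eta$ is normal, $g$ is then a flat morphism on an open set $U$ whose complement has codimension at least two. The divisor $K_B$ is pseudo-effective.

\smallskip\noindent\textbf{Step 1.} \emph{We construct a family of complete curves in $U$.}
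Embed $X_\eta$ in a projective space, and let $S$ be a general linear section of dimension $m$. It is integral, and $S\setminus U$ has codimension at least two in it. It meets a given nonempty fiber of $g|_U$ in a nonempty finite set, so $S\dashrightarrow B$ is dominant and generically finite. Choose $m$ further general linear forms. Their common zero set $\Sigma\subset S$ is finite and contained in $U$. They define a dominant morphism $S\setminus\Sigma\to\bP^{m-1}_k$, under which $S\setminus U$ is not dominant.

Choose a smooth projective model $Y_\eta$ of the Galois closure of $K(S)/K(B)$ which maps to $S$, to $B$ and to $\bP^{m-1}_k$. Embed it in some $\bP^n_k$, and let $Y$ be the normalization of its closure in $\bP^n_R\times_RX\times_R\bP^{m-1}_R$. We obtain morphisms
\[
\iota\colon Y\to X,\qquad \lambda\colon Y\to\bP^{m-1}_R,\qquad h\colon Y_\eta\to B.
\]
The generic fiber $C$ of $\lambda$ is a smooth projective integral curve over $K(\bP^{m-1}_k)$. It lies in $V=\iota^{-1}(U)$, because $S\setminus U$ does not dominate $\bP^{m-1}_k$.

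\smallskip\noindent\textbf{Step 2.} \emph{The divisor $h^*K_B|_C$ is not $\bQ$-effective.}
Let $E$ be given by Proposition \ref{prop:transfer}. Since $C\subset V$ and $K_C\sim K_{Y_\eta}|_C$, we have $K_C-E|_C\sim h^*K_B|_C$. Let $R'$ be the local ring of $\bP^{m-1}_R$ at the generic point of its closed fiber. It is a DVR of mixed characteristic. The base change of $\lambda$ to $R'$ is flat and projective, with generic fiber $C$. It is a localization of $Y$, so it splits with poles along $E$. The claim is now Lemma \ref{lem:key} over $R'$.

\smallskip\noindent\textbf{Step 3.} \emph{We derive a contradiction.}
Let $H$ be the pullback to $Y_\eta$ of the hyperplane class of $S$, which is nef and big. It differs from $\lambda^*\sO(1)$ by a divisor supported on $\iota^{-1}(\Sigma)$, and $h$ maps this set to the finite set $g(\Sigma)$. Therefore
\[
\deg(h^*K_B|_C)=h^*K_B\cdot(\lambda^*\sO(1))^{m-1}=h^*K_B\cdot H^{m-1}\geq0.
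\]
By Step 2 this degree is zero. By Lemma \ref{lem:num}, $K_B$ is then numerically equivalent to an effective $\bQ$-divisor.

Take a projective birational morphism $\mu\colon W\to X$ such that $W_\eta$ is smooth and maps to $B$. By Lemma \ref{lem:derived}, the map $\sO_{X_\eta}\to\bR\mu_*\sO_{W_\eta}$ splits. By Kov\'acs' criterion \cite[Theorem 1]{Kov}, such a splitting forces $X_\eta$ to have rational singularities. Thus $H^1(W_\eta,\sO_{W_\eta})=0$ by \eqref{eq:H1}. Since one-forms pull back injectively, Hodge symmetry gives $H^1(B,\sO_B)=0$. So numerically trivial divisors on $B$ are torsion, and $K_B$ is $\bQ$-effective. As $C$ dominates $B$, the divisor $h^*K_B|_C$ is $\bQ$-effective as well. This contradicts Step 2.
\end{proof}

\begin{corollary}\label{cor:base}
Let $f\colon X\to Z$ be a flat projective morphism of integral schemes with $X$ normal, $f_*\sO_X=\sO_Z$, and $K(Z)$ of characteristic zero. Suppose that $X\times_Z\Spec(\sO_{Z,z})$ is globally $+$-regular for one point $z\in Z$ of residue characteristic $p>0$. This holds in particular if $Z$ has mixed characteristic and $(X,\Delta)$ is globally $+$-regular for some $\Delta$. Then the generic fiber of $f$ is rationally connected, and every geometric fiber is rationally chain connected.
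\end{corollary}

\begin{proof}
Localizing further, we may assume that $z$ is a generic point of the locus $\{p=0\}$. The scheme $Z$ is normal because $f_*\sO_X=\sO_Z$, so $R=\sO_{Z,z}$ is a DVR. Now $X\times_Z\Spec(R)$ is as in Setting \ref{setting} and has the same generic fiber as $f$. Apply Theorem \ref{thm:all} and Lemma \ref{lem:special}.
\end{proof}

\begin{thebibliography}{\"OPT+26}

\bibitem[AO01]{AO} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001), 89--100.

\bibitem[Bea96]{Bea} A.~Beauville, \emph{Complex algebraic surfaces}, 2nd ed., Cambridge University Press, 1996.

\bibitem[BBC23]{BBC} M.~Benozzo, I.~Brivio and C.-K.~Chang, \emph{On the superadditivity of anticanonical Iitaka dimension}, arXiv:2309.16580.

\bibitem[Bha12]{Bha12} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012), 1757--1786.

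\bibitem[Bha20]{Bha20} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+23]{BMP} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023), 69--227.

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[Cam92]{Cam92} F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 539--545.

\bibitem[GLP+15]{GLP} Y.~Gongyo, Z.~Li, Zs.~Patakfalvi, K.~Schwede, H.~Tanaka and H.~R.~Zong, \emph{On rational connectedness of globally $F$-regular threefolds}, Adv. Math. \textbf{280} (2015), 47--78.

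\bibitem[GHS03]{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HM07]{HM07} C.~D.~Hacon and J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007), 119--136.

\bibitem[Har66]{Har66} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. \textbf{20}, Springer, 1966.

\bibitem[JLR26]{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KMM92]{KMM92} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem[Kov00]{Kov} S.~J.~Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000), 187--191.

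\bibitem[KV23]{KV} J.~Krah and C.~Vial, \emph{On proper splinters in positive characteristic}, arXiv:2309.02511.

\bibitem[Lip09]{Lip} J.~Lipman, \emph{Notes on derived functors and Grothendieck duality}, in Lecture Notes in Math. \textbf{1960}, Springer, 2009.

\bibitem[Nak04]{Nak} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[OAI26]{OAI} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[\"OPT+26]{OPTWX} E.~A.~\"Ozavc\i, Zs.~Patakfalvi, K.~Tucker, J.~Waldron and Z.~Xu, \emph{On rational chain connectedness of globally $+$-regular varieties}, arXiv:2602.16945.

\bibitem[RG71]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Zha06]{Zha06} Q.~Zhang, \emph{Rational connectedness of log $\bQ$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006), 131--142.

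\end{thebibliography}

\end{document}
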